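\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{{\cal A}}\newcommand{\cB}{{\cal B}}\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}\newcommand{\cF}{{\cal F}}\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}\newcommand{\cL}{{\cal L}}\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}\newcommand{\cR}{{\cal R}}\newcommand{\cS}{{\cal S}}
\newcommand{\ZZ}{{\mathbb Z}}\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\Gr}{\on{Gr}}\newcommand{\bGr}{{\bf Gr}}\newcommand{\Fl}{\on{Fl}}
\newcommand{\SO}{\on{SO}}\newcommand{\Sp}{\on{Sp}}\newcommand{\Or}{\on{O}}
\newcommand{\St}{\on{St}}\newcommand{\Sym}{\on{Sym}}\newcommand{\Rep}{\on{Rep}}
\newcommand{\Hom}{\on{Hom}}\newcommand{\RHom}{\on{RHom}}\newcommand{\Ext}{\on{Ext}}
\newcommand{\Perf}{\on{Perf}}\newcommand{\rk}{\on{rk}}\newcommand{\gr}{\on{gr}}
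\newcommand{\iso}{\;\widetilde\to\;}
\newcommand{\sect}[1]{\bigskip\medskip\centerline{\scshape #1}\nopagebreak}
\newcommand{\pa}[1]{\medskip\noindent #1\ }
\newtheorem{Lm}{Lemma}\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}\newtheorem{Cor}{Corollary}
\theoremstyle{remark}\newtheorem{Rem}{Remark}
\theoremstyle{definition}\newtheorem{Def}{Definition}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1.}}

\begin{document}
\title{Waldspurger and Bessel categories for ramified orthogonal pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Lysenko proved a geometric multiplicity one theorem for the Waldspurger model of $\on{GL}_2$, for a split or nonsplit torus with an unramified character. We extend it to all Gross--Prasad pairs $\SO(V)\times\SO(W)$ over $k((t))$ with $\dim W\ge2$. The corank is any odd number, and the even orthogonal group may be ramified. When $\SO(W)$ is a torus, its character may have any conductor.

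We also determine the whole category. It is the derived category of equivariant modules over an exterior algebra. In the ramified case these are the representations of the degenerate supergroup $\on{OSp}(2m-1|2n)$. For a ramified character the category is semisimple.
\end{abstract}

\sect{1. Introduction}

\pa{1.1} Consider quadratic spaces $W\subset V$ over a local field, with $W^\perp$ split of odd dimension. The Bessel subgroup of $\SO(V)\times\SO(W)$ is an extension of $\SO(W)$ by a unipotent group, and it carries a character. The spherical functions that transform by this character and have compact support modulo the Bessel subgroup form a module over the Hecke algebra.

For $\dim V=3$, $\dim W=2$ this is the Waldspurger module. A strong form of multiplicity one says that it is free of rank one (\cite{W}, Lemma~8). For unramified groups of higher rank the Hecke eigenfunctions were computed in \cite{BFF} and \cite{KMS}.

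\pa{1.2} Now let $F=k((t))$ with $k$ algebraically closed of characteristic $p>2$. One of the two groups is even orthogonal. It is either split (the {\it split case}) or ramified (the {\it nonsplit case}).

Lysenko (\cite{L1}, Theorem~4) replaced the Waldspurger module by a category of perverse sheaves. He proved that the irreducible Hecke functors carry the basic object to the irreducible objects, and he observed that the category is not semisimple. In \cite{L2} he treated $\dim V=5$, $\dim W=2$. Both papers cover the split and the nonsplit case, with an unramified character of the torus.

In the split case with $\dim V=\dim W+1$, Braverman, Finkelberg and Travkin \cite{BFT} described the whole derived category, over $\mathbb C$. For split groups in other coranks the answer is predicted by \cite{BFT} and \cite{BZSV}; see also (\cite{TY2}, Conjecture~1.1.2). The analogue for general linear groups is proved in \cite{TY1}. We know of no earlier result for nonsplit pairs other than those of \cite{L1,L2}, and of none for ramified characters.

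\pa{1.3} We define the Bessel category $\cD$ for every pair with $\dim W\ge2$. If $\dim W=2$, it depends on a character sheaf $\chi$ on the parahoric subgroup of the torus, and $\chi$ may be wildly ramified.

Let $\Gamma$ be the inertia invariants in the dual group of $\SO(V)\times\SO(W)$. It has the form $\Sp_{2n}\times\SO_{2m}$ in the split case and $\Sp_{2n}\times\Or_{2m-1}$ in the nonsplit case. Let $M$ be the tensor product of the standard representations of the two factors if $\chi$ is trivial, and $M=0$ otherwise. So $M$ is always the space of inertia invariants that defines the local Rankin--Selberg $L$-factor.

Our main result is Theorem~\ref{Th1}. It says that the irreducible objects of $\cD$ are exactly the Hecke translates $\cB_\lambda=U^\lambda*\cB_0$ of the basic object, where $U^\lambda$ runs over the irreducible representations of $\Gamma$. Moreover,
$$
\cD\iso \on{D}^b(\mbox{finite-dimensional $\Gamma$-equivariant $\wedge M$-modules}).
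$$
The first assertion for $\dim V=3$ and trivial $\chi$ is the local form of Lysenko's theorem. Our main interest is in the ramified cases. The split case follows from the same proof, so we include it.

We do not discuss fusion, or the action of the full derived Satake category. For $\dim W\ge3$ we do not treat the twist by the ramified quadratic character of the spinor norm.

\pa{1.4} As in \cite{BF,BFT}, the problem is to compute an Ext algebra $A$, which is formal by purity. A ramified point cannot be moved, so fusion does not give the commutativity of $A$. Instead we show that $A$ is generated in degree one (Sect.~6). This rests on the fact that every irreducible representation of $\Gamma$ has a weight on which $2\check\rho$ takes the value $0$ or $1$. Commutativity can then be read off from $A^2$.

In corank one we compute $A^{\le2}$ and the growth of $A$ from the stalks of spherical sheaves (Sect.~5). Higher corank is reduced to corank one by a Pieri rule, in the spirit of \cite{NP}. We solve the resulting recursion by the Bernstein--Szeg\H{o} polynomials (\cite{Sz}, Sect.~2.6; see \cite{DMR} for root systems). The descent from $(V,W)$ to a smaller pair used in Sect.~4 is familiar from the theory of Whittaker--Shintani functions (cf.\ \cite{KMS}).

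\sect{2. Bessel categories}

\pa{2.1 {\scshape Notation}} Set $\cO=k[[t]]$. We use $\Qlb$-sheaves with $\ell\ne p$, and fix a nontrivial Artin--Schreier sheaf $\cL$ on $\mathbb A^1$. Derived categories carry their dg enhancements. Write $\langle1\rangle=[1](\frac12)$, and write $\cF^!_y$ for the $!$-fibre of $\cF$ at a point $y$.

All quadratic spaces over $F$ are nondegenerate, and those of odd dimension are assumed to have discriminant 1. Such a space $E$ is either split, or has even dimension and discriminant $t$. In the latter case we call it {\it nonsplit}.

For $E$ split, let $\Gr_E$ classify the self-dual lattices. For $E$ nonsplit, let $\Gr_E$ classify the lattices $L\subset L^\vee$ with $L^\vee/L$ of length one, together with an {\it orientation}. This is one of the two elements $\epsilon\in L^\vee/L$ with $t(\epsilon,\epsilon)\equiv1$ mod $t$. In both cases $\Gr_E$ is the quotient of $\SO(E)(F)$ by a special parahoric subgroup. Set
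$$
\check G_E=\left\{\begin{array}{ll}
\Sp_{2n},&\dim E=2n+1,\\
\SO_{2n},&\dim E=2n,\ E\mbox{ split},\\
\Or_{2n-1},&\dim E=2n,\ E\mbox{ nonsplit}.
\end{array}\right.
$$
Let $\St_E$ be its standard representation, and $U^\lambda$ its irreducible representation of highest weight $\lambda$. The weights of $\Or_{2n-1}$ are written $(\lambda_1,\dots,\lambda_{n-1};\varepsilon)$ with $\varepsilon\in\ZZ/2$. Here $\varepsilon=1$ corresponds to the element $-1$ acting on the anisotropic plane of $E$.

By \cite{MV} and (\cite{Z}, Theorems~0.1--0.3), the tensor category of spherical perverse sheaves on $\Gr_E$ is $\Rep(\check G_E)$. The representation $U^\lambda$ corresponds to the IC-sheaf $\cA_\lambda$ of the cell $\Gr^\lambda_E$, which has dimension
$$
d(\lambda)=\langle\lambda,2\check\rho\rangle=\textstyle\sum_i(\dim E-2i)\lambda_i .
$$
Set $m^\nu_\lambda=\sum_i\dim{\cal H}^{-d(\nu)-i}(\cA_\lambda)_\nu\,q^i$. By \cite{Lu,Br} and \cite{Z}, this is a polynomial in $q^2$, namely the Poincar\'e polynomial of the Brylinski--Kostant filtration on the weight space $U^\lambda(\nu)$. We use the following consequences:
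\begin{itemize}
\item $m_\lambda^\nu(0)=\delta_{\lambda\nu}$, $\;m_\lambda^\nu(1)=\dim U^\lambda(\nu)$ and $\deg m_\lambda^\nu\le d(\lambda)$;
\item the coefficient of $q^2$ in $m^0_\lambda$ is the multiplicity of $U^\lambda$ in the derived Lie algebra of $\check G_E$ (\cite{K}).
\end{itemize}

\pa{2.2 {\scshape Bessel data}} Let $\dim W\ge2$, $r\ge0$ and
$$
V_0=Fe\oplus W,\qquad V=V_0\oplus\bigoplus_{i=1}^r(Fv_i\oplus Fv_{-i}),
$$
where the sums are orthogonal and the $(v_i,v_{-i})$ are hyperbolic pairs. We take $(e,e)=1$ in the split case and $(e,e)=t$ in the nonsplit case. After rescaling the form, every pair $W\subset V$ of odd corank is of this kind. In the nonsplit case either $V$ or $W$ is nonsplit.

Set $G=\SO(V)$, $H=\SO(W)$, $\check G=\check G_V$, $\check H=\check G_W$ and $\Gamma=\check G\times\check H$. For a weight of $\Gamma$, $d(\lambda)$ is the sum over the two factors, and $\lambda_1$ is the first coordinate of its $\check G$-component.

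Fix $L_W\in\Gr_W$, with stabilizer $K_H$, and fix $L_0\in\Gr_{V_0}$ containing $\cO e\oplus L_W$. The stabilizer of $L_0$ in $H(F)$ is again $K_H$. This gives an embedding $\iota:\Gr_W\to\Gr_{V_0}$.

Let $\chi$ be a multiplicative rank one local system on $K_H$, assumed trivial if $\dim W\ge3$. For trivial $\chi$ set $c=0$.

Suppose $\dim W=2$. Then $H(F)=\tilde F^*/F^*$ for a quadratic \'etale algebra $\tilde F$ with ring of integers $\tilde\cO$. Put $T_b=(\cO+t^b\tilde\cO)^*/\cO^*$. These groups are connected, $T_0=K_H$, and $T_b$ is pro-unipotent for $b\ge1$. The {\it conductor} $c$ is the least $b$ such that $\chi$ is trivial on $T_b$.

In this case $\Gr_{V_0}(k)$ is the set of vertices of the tree of $\on{PGL}_2$. The subset $\iota(\Gr_W)$ is a line or an edge, and $H(F)/K_H$ acts on it simply transitively. The distance from $L$ to $\iota(\Gr_W)$ is the least $b$ with $t^be\in L$. The vertices at distance $b$ with a given nearest point form one $K_H$-orbit, with stabilizer $T_b$ (cf.\ \cite{L1}, Sect.~8.1).

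\smallskip
Returning to the general case, set $e^*=t^{-1}e$ if $V$ is nonsplit, and $e^*=t^ce$ otherwise. For $L\in\Gr_{V_0}$ define $h(L)$ by $(L,e^*)=t^{-h(L)}\cO$. Let $Y_b\subset\Gr_{V_0}$ be the closed subset $h\le b$. Write $\tau_b$ for the $!$-restriction to $Y_b$ followed by the direct image.

If $\chi$ is trivial, then $Y_{-1}$ is empty, as one sees from the valuation of $(e^*,e^*)$. In this case set $x_0=L_0$. If $\chi$ is nontrivial, then $Y_{-1}$ supports no nonzero $(K_H,\chi)$-equivariant sheaf, and we choose any $x_0$ with $h(x_0)=0$.

Let $N\subset G$ be the unipotent radical of the stabilizer of the flag $X_i=\langle v_1,\dots,v_i\rangle$, $i\le r$. The group $H(F)$ preserves the character
$$
\psi:N(F)\to\mathbb A^1,\qquad \psi(u)=\on{Res}\Big(\sum_{i<r}(uv_{i+1},v_{-i})+(ue^*,v_{-r})\Big)dt .
$$

\pa{2.3 {\scshape Stratification}} For $a\in\ZZ^r$ define $\imath_a:\Gr_{V_0}\to\Gr_V$ by
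$$
\imath_a(L)=L\oplus\textstyle\bigoplus_i(\cO t^{a_i}v_i\oplus\cO t^{-a_i}v_{-i}).
$$
The subsets $S_a=N(F)\imath_a(\Gr_{V_0})$ stratify $\Gr_V$. If $S_{a'}$ meets the closure of $S_a$, then $a'_1+\dots+a'_i\le a_1+\dots+a_i$ for all $i$. We view $x_0$ as a point of $\Gr_V$ via $\imath_0$.

Let $N_0\subset N(F)$ be the stabilizer of $\imath_0(L_0)$, and let $N_j$ be its conjugate by $t^{-j(r,\dots,1)}$. These pro-unipotent groups exhaust $N(F)$ and are normalized by $K_H$.

Let $\cD_0$ be the bounded constructible $(K_H,\chi)$-equivariant derived category of $\Gr_{V_0}$; its objects have support of finite type. As in \cite{G}, take the ind-completion of the same category for $\Gr_V$, and consider its objects $\cF$ that are $(N_j,\psi^*\cL)$-equivariant for all $j$. For such an object set
$$
\cF_a=\imath_a^!\cF\langle d(a)\rangle .
$$

\begin{Def} The {\it Bessel category} $\cD$ consists of those $\cF$ for which all $\cF_a$ lie in $\cD_0$ and almost all vanish. Write $\cD^{\ge0}$ for the objects such that all $\cF_a$ are in perverse degrees $\ge0$.
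\end{Def}

For $r=0$ we have $\cD=\cD_0$. A $K_HN(F)$-orbit on $\Gr_V$ is called {\it relevant} if $\chi\boxtimes\psi^*\cL$ is trivial on the stabilizers of its points.

\begin{Lm}\label{Lm_strata} Let $r\ge1$. The stratum $S_a$ carries no nonzero equivariant object unless $a_1\ge\dots\ge a_r\ge0$. For such $a$, the functor $\imath_a^!$ identifies the equivariant objects on $S_a$ with the $(K_H,\chi)$-equivariant objects on $Y_{a_r}$.
\end{Lm}
\begin{proof} The fibres of $S_a\to\Gr_{V_0}$ are $N(F)$-orbits with connected pro-unipotent stabilizers. On the stabilizer of $\imath_a(L)$, the summands of $\psi$ run independently over $t^{a_i-a_{i+1}}\cO$ and $t^{a_r}(L,e^*)$.
\end{proof}

Let $\delta_0\in\cD_0$ be the irreducible perverse sheaf attached to the orbit $K_Hx_0$. Let $\delta\in\cD$ be the $*$-extension of the corresponding object on $S_0$. The boundary of $S_0$ carries no equivariant objects, so
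\begin{equation}\label{eq_hom}
\RHom(\delta,\cF)=\RHom(\delta_0,\cF_0).
\end{equation}

\pa{2.4} Spherical sheaves for $G$ and for $H$ act on equivariant objects by commuting convolutions. We write $U*\cF$ for the resulting action of $U\in\Rep(\Gamma)$. It preserves $\cD$ by Lemma~\ref{Lm_Pieri} below. Set
$$
M=\St_V\otimes\St_W\ \mbox{ if $\chi$ is trivial},\qquad M=0\ \mbox{ otherwise}.
$$
We regard the ordinary polynomial algebra $\Sym M$ as a dg algebra with zero differential and with $M$ in degree one. Write $\Perf^\Gamma(\Sym M)$ for its category of equivariant perfect modules.

\begin{Th}\label{Th1}
1) The subcategory $\cD^{\ge0}$ defines a bounded t-structure on $\cD$, for which the Hecke functors are exact. The relevant orbits $O_\lambda$ are indexed by the dominant weights of $\Gamma$. The heart $\cP$ has exactly one irreducible object $\cB_\lambda$ with support $\bar O_\lambda$, and no other irreducible objects. We have $\cB_0=\delta$ and
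$$
U^\lambda*\cB_0\iso\cB_\lambda .
$$
2) There is an equivalence $\cD\iso\Perf^\Gamma(\Sym M)$ commuting with $\Rep(\Gamma)$ and sending $\cB_0$ to $\Sym M$. In particular,
$$
\Ext^i(\cB_\lambda,\cB_\mu)\iso\Hom_\Gamma(U^\lambda,U^\mu\otimes\Sym^iM).
$$
3) The category $\cP$ is equivalent to that of finite-dimensional $\Gamma$-equivariant $\wedge M$-modules, and $\on{D}^b(\cP)\iso\cD$. It is semisimple if and only if $\chi$ is nontrivial.
\end{Th}

\begin{Rem} Let $\dim V=3$ and let $\chi$ be trivial. Summing $\cB_{(d,w)}$ over $w\in H(F)/K_H$ gives the $\on{PGL}_2$-version of the sheaf $\tilde{\cal W}_d$ of (\cite{L1}, Sect.~8.3). An unramified character only twists its equivariant structure. So 1) contains the local form of (\cite{L1}, Theorem~4).

In the nonsplit case, 2) shows that the $H(F)$-equivariant group $\Ext^i(\tilde{\cal W}_a,\tilde{\cal W}_b)$ is a line if $|a-b|\le i\le a+b$ and $i\equiv a+b$ mod 2, and vanishes otherwise.
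\end{Rem}

\sect{3. Hecke functors}

\pa{3.1} The action of $\Rep(\check H)$ commutes with $\cF\mapsto\cF_a$. Every irreducible representation of $\check G$ occurs in a tensor power of $\St_V$, and $\St_V$ acts as follows.

\begin{Lm}\label{Lm_Pieri} Let $r\ge1$, $\cF\in\cD$ and $a_1\ge\dots\ge a_r\ge0$. Then $(\St_V*\cF)_a$ is a successive extension of
$$
\tau_{a_r}\cF_{a\pm\epsilon_i}\quad(1\le i\le r)\qquad\mbox{and}\qquad\tau_{a_r}(\St_{V_0}*\cF_a),
$$
with one exception. If $V$ is nonsplit and $a_r=0$, the last complex has a direct summand $\on{or}^*\cF_a\langle2-\dim V_0\rangle$, which must be omitted. Here $\on{or}$ reverses the orientation.
\end{Lm}
\begin{proof} Let $L\in Y_{a_r}$ and $\Lambda=\imath_a(L)$. The fibre over $\Lambda$ of the Hecke correspondence is the quadric $Q$ of isotropic lines in $\Lambda/t\Lambda$. A primitive isotropic $v\in\Lambda$ gives the lattice $\cO t^{-1}v+\{u\in\Lambda\mid(u,v)\in t\cO\}$.

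If $V$ is nonsplit, $Q$ is the cone over a smooth quadric of odd dimension, and its vertex corresponds to $\on{or}(\Lambda)$. So $Q$ is always rationally smooth, and the $!$-fibre of $\St_V*\cF$ at $\Lambda$ is $\on{R}\Gamma(Q,\cF|^!_Q)\langle2-\dim V\rangle$.

Write $\bar X_i$ for the image of $X_i\cap\Lambda$ in $\Lambda/t\Lambda$, and $Q_0$ for the quadric attached to $L$. We cut $Q$, in families over $Y_{a_r}$, into the following pieces:
\begin{itemize}
\item the lines in $\bar X_i-\bar X_{i-1}$, an affine space of dimension $i-1$ through $\imath_{a-\epsilon_i}(L)$;
\item the lines in $\bar X_{i-1}^\perp-\bar X_i^\perp$, an affine space of dimension $\dim V-1-i$ through $\imath_{a+\epsilon_i}(L)$;
\item the lines in $\bar X_r^\perp-\bar X_r$, an $\mathbb A^r$-bundle over $Q_0$ with the section $\imath_a$.
\end{itemize}
Except for the fibre over the vertex of $Q_0$, each of these affine spaces is an orbit of the stabilizer of $\Lambda$ in $N(F)$. The character $\psi$ vanishes on that stabilizer, so $\cF$ is constant along the affine space. A space of dimension $s$ contributes the shift $\langle2s\rangle$. Since $d(\epsilon_i)=\dim V-2i$, we get the stated terms.

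It remains to examine the fibre over the vertex when $V$ is nonsplit. Let $e_0\in L$ span the radical of $L/tL$. The fibre consists of the translates of $\on{or}(\Lambda)$ by $\exp(t^{-1}u\wedge e_0)$, with $u\in\bar X_r$. On it $\psi$ is a linear function, which is nonzero exactly when $t^{a_r}e^*\notin L$.

Now $t^{a_r}e^*$ lies in $L^\vee$ and has norm $t^{2a_r-1}$. So it lies outside $L$ exactly when $a_r=0$, and then the fibre contributes zero. In that case $Q_0\cap Y_0$ is the disjoint union of the vertex and a hyperplane section. The vertex gives the summand in the statement.
\end{proof}

\pa{3.2} Set $\bGr=\Gr_V\times\Gr_W$. We identify the $K_HN(F)$-orbits on $\Gr_V$ with the $H(F)N(F)$-orbits on $\bGr$, where $H(F)$ acts diagonally. Then $U^\lambda*$ is the usual Hecke functor for $G\times H$.

Let $O_0$ be the orbit of $x_0$. For $y\in\bGr$ let $\Phi_\lambda(y)$ be the variety of those $x\in O_0$ with respect to which $y$ is in position $\le\lambda$. By base change,
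\begin{equation}\label{eq_fibre}
(U^\lambda*\delta)^!_y\iso\on{R}\Gamma_c(\Phi_\lambda(y),\cA_{\lambda^*}\otimes\cL')^*\langle-c\rangle ,
\end{equation}
where $\lambda^*=-w_0\lambda$ and $\cL'$ is a rank one local system. Write $\lambda=(a,\lambda')$, with $a\in\ZZ^r$ and $\lambda'$ a dominant weight for the pair $(V_0,W)$.

\begin{Lm}\label{Lm_top} We have $\Phi_\lambda(\imath_ay)=\imath_0\Phi_{\lambda'}(y)$, and position exactly $\lambda$ corresponds to position exactly $\lambda'$.
\end{Lm}
\begin{proof} The Schubert variety of type $\lambda^*$ centred at $\imath_a(y)$ meets only those $S_b$ for which all partial sums of $b$ are $\ge0$. So its intersection with $S_0$ is closed, hence projective. The fibres of $S_0\to\Gr_{V_0}$ are ind-affine and are contracted onto $\imath_0(\Gr_{V_0})$ by a torus preserving the Schubert variety. So the intersection lies in $\imath_0(\Gr_{V_0})$. Finally, $(-a,\kappa)$ is a weight of $U^{\lambda^*}$ if and only if $\kappa$ is a weight of $U^{\lambda'^*}$, and extremal weights correspond.
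\end{proof}

Consider the $\Gamma$-equivariant dg algebra
$$
{\bf A}=\bigoplus_\lambda\RHom(\delta,U^\lambda*\delta)\otimes(U^\lambda)^*
$$
and its cohomology $A$. By adjunction,
\begin{equation}\label{eq_ext}
\Ext^i(U*\delta,U'*\delta)=\Hom_\Gamma(U,U'\otimes A^i).
\end{equation}

\pa{3.3 {\scshape Proof of Theorem~\ref{Th1} for nontrivial $\chi$}} By 2.2 and Lemma~\ref{Lm_strata}, the relevant orbits are indexed by
$$
\lambda=(a_1\ge\dots\ge a_r\ge h\ge0;\ w),\qquad w\in H(F)/K_H .
$$
These are the dominant weights of $\Gamma$. The stabilizers are connected and pro-unipotent. Write $\cF_\lambda=\cF^!_y\langle d(\lambda)+c\rangle$ for $y\in O_\lambda$.

A vertex of the tree at distance $b\ge1$ from $\iota(\Gr_W)$ has one neighbour at distance $b-1$. Its other neighbours form an affine line on which $T_b$ acts transitively. Combine this with Lemma~\ref{Lm_Pieri}. We find that $(\St_V*\cF)_\lambda$ is a successive extension of the $\cF_{\lambda\pm\epsilon_i}$, $1\le i\le r+1$, for which $\lambda\pm\epsilon_i$ is dominant.

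This is also the rule for tensoring with the minuscule representation $\St_V$. So, for $U=\St_V^{\otimes s}\otimes w$, the complex $(U*\delta)_\lambda$ sits in degree zero and has dimension $[U:U^\lambda]$.

For $y\in O_\lambda$ the variety $\Phi_\lambda(y)$ is a point, by Lemma~\ref{Lm_top} and the description of the tree. So $(U^\lambda*\delta)_\lambda$ is a line. Comparing dimensions, we get $(U^\lambda*\delta)_\kappa=0$ for $\kappa\ne\lambda$.

Thus $U^\lambda*\delta$ is the $*$-extension from $O_\lambda$ of the rank one object in perverse degree zero. These objects generate $\cD$. Since $\RHom(\delta,\cF)$ is the normalized $!$-fibre at $x_0$, we also get $A=\Qlb$. The theorem follows from (\ref{eq_ext}). \qed

\medskip
{\it From now on $\chi$ is trivial}, and we define $\cB_\lambda=U^\lambda*\delta$. All the data now descend to a finite field, so we may use weights.

\sect{4. Orbits in corank one}

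\pa{4.1} In Sect.~4 and 5 we assume $r=0$. Let $\Fl$ be the flag variety of $G\times H$. For $x=(L,L')\in\bGr$ let ${\bf K}_x$ be its stabilizer in $G(F)\times H(F)$, and let $H_x$ be its stabilizer in the diagonal $H(F)$.

The group ${\bf K}_x$ acts transitively on $\Fl(F)$. Dividing by its congruence subgroups presents $\Fl(F)$ as a projective limit of irreducible $k$-varieties. We call the limit of their Zariski topologies the {\it $x$-topology}.

\begin{Pp}\label{Pp_orbits}
i) $H$ has an open orbit $\Fl^0\subset\Fl$ isomorphic to $H$.\\
ii) For each $j$, the pairs with $t^j(\cO e+L')\subset L$ form finitely many $H(F)$-orbits.\\
iii) Some orbit of $H_x$ on $\Fl^0(F)$ is dense in $\Fl(F)$ for the $x$-topology.\\
iv) The group $H_x$ is connected.
\end{Pp}
\begin{proof} We prove i)--iii) by induction on $\dim V$. We start from $\dim V=2$, $\dim W=1$, where $H$ and $\Fl$ are points and $\Gr_V$ is discrete. Let $\dim V\ge3$.

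\Step1 An isotropic line $I\not\subset W$ is spanned by a unique vector $e+e'$, with $e'\in W$ and $(e',e')=-(e,e)$. By Witt's theorem these lines form one $H$-orbit. The stabilizer of $I$ is $H'=\SO(V')$, where $V'=W\cap e'^\perp\iso I^\perp/I$. The flags for $(V,W)$ that begin with $I$ are the flags for the pair $(W,V')$. This gives i).

\Step2 Define $b$ by $(t^be,L)=\cO$. Call $I$ {\it adapted} to $L$ if $(t^be,L\cap I)=\cO$. The lattice $L$ is spanned by isotropic vectors, so this is a nonempty open condition for the $x$-topology. For an adapted $I$ set $L_I=L\cap V'$. There are two cases.

If $t^be\in L$, the plane $\cO t^be+(L\cap I)$ is unimodular. So $L$ is the orthogonal sum of this plane and $L_I$, and an orientation of $L$ is the same as an orientation of $L_I$.

If $t^be\notin L$, then $V$ is nonsplit, $b=-1$, and $L=\cO e\oplus L_1$ with $L_1\subset W$ self-dual and $e'\in L_1$. The lattice $L_1$ is one of the two self-dual lattices containing $\cO e'\oplus L_I$. This choice amounts to an orientation of $L_I$. The orientation of $L$ is fixed by $H(F)$.

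In both cases $L_I$ is a point of $\Gr_{V'}$, and it equals $(L\cap I^\perp)/(L\cap I)$. Moreover $L$ is recovered from $(I,b,L_I)$, up to its orientation in the second case. Put $x'=(L',L_I)$. Then the stabilizer of $I$ in $H_x$ is $H'_{x'}$. For fixed $b$, the map from $H(F)$-orbits of triples $(L,L',I)$ to $H'(F)$-orbits of pairs $x'$ is at most two to one.

\Step3 If $t^j(\cO e+L')\subset L$, then $L\subset t^{-j-1}(\cO e+L')$ by duality. So $b$ is bounded in terms of $j$, and so are $e'$ and $L_I$ relative to $L'$. By induction, the corresponding triples form finitely many orbits. This proves ii).

It also shows that $H_x$ has finitely many orbits on the adapted lines. One of them, say $H_xI$, is therefore dense. The projection from $\Fl(F)$ to the isotropic lines is open. Its fibre over $I$ is the set of flags for $(W,V')$ with the $x'$-topology, and there $H'_{x'}$ has a dense orbit by induction. This proves iii).

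\Step4 Let $B\in\Fl^0(F)$ have a dense $H_x$-orbit. The group $H_x$ has finitely many components, so $H_x^0gB$ is dense for every $g\in H_x$. At each finite level the images of $H^0_xgB$ and $H_x^0B$ are dense and constructible, so they meet.

Hence $H_x^0g$ contains elements that move $B$ arbitrarily little in the $t$-adic topology. By i), such elements are $t$-adically close to 1, so they lie in $H^0_x$. This proves iv).
\end{proof}

\sect{5. Multiplicity one in corank one}

\pa{5.1} For a dominant weight $\nu$ of $\check H$ define $\bar\nu$ by $\iota(\Gr_W^\nu)\subset\Gr_V^{\bar\nu}$. Set $\Delta(\nu)=d(\bar\nu)-d(\nu)$. Then $\bar\nu$ has the coordinates $|\nu_i|$, completed by zeros, and $\Delta(\nu)=\sum|\nu_i|$.

There is one exception. Let $W$ be nonsplit of dimension $2m$, and let $\nu=(\nu_1,\dots,\nu_l,0,\dots,0;1)$ have exactly $l\le m-1$ nonzero coordinates. Then
$$
\bar\nu=(\nu_1,\dots,\nu_l,1,0,\dots,0),\qquad\Delta(\nu)=\textstyle\sum\nu_i+2(m-l)-1 .
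$$
Indeed, the element $-1$ of the anisotropic plane interchanges the two ends of the edge described in 2.2.

\begin{Pp}\label{Pp_low} We have $A^{<0}=0$, $A^0=\Qlb$, and isomorphisms of $\Gamma$-modules $A^1\iso M$, $A^2\iso\Sym^2M$. Moreover, $\dim A^{\le D}\ge CD^{\dim M}$ for some $C>0$ and all large $D$.
\end{Pp}
\begin{proof} The multiplicity space of $(U^\lambda\otimes U^\mu)^*$ in $A$ is $\Ext^\bullet_{K_H}(\cA_\mu,\iota^!\cA_\lambda)$. Filter it by the cells $\Gr_W^\nu$. Each cell is smooth of codimension $\Delta(\nu)$ in $\Gr_V^{\bar\nu}$, so it contributes the series
\begin{equation}\label{eq_monopole}
q^{\Delta(\nu)}\,m_\lambda^{\bar\nu}\,m_\mu^\nu\,P_\nu .
\end{equation}
Here $P_\nu$ is the Poincar\'e series of $\on{H}^\bullet_{K_H}(\Gr_W^\nu)$, a polynomial ring on $\rk\check H$ generators of even degree. All contributions have the parity of $d(\lambda)+d(\mu)$. So the spectral sequence degenerates, and the multiplicity is the sum of (\ref{eq_monopole}) over $\nu$.

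We have $\Delta(\nu)\ge1$ for $\nu\ne0$. This gives $A^{\le0}$, and the weights with $\Delta(\nu)=1$ give $A^1=M$.

Write $M=E_1\otimes E_2$, with $E_1$ symplectic and $E_2$ orthogonal. Then
$$
\Sym^2M=\mathfrak{sp}(E_1)\oplus\mathfrak{so}(E_2)\oplus\big(\Sym^2E_1\otimes\Sym_0^2E_2\big)\oplus\big(\wedge^2_0E_1\otimes\wedge^2E_2\big),
$$
where the subscript 0 means that the invariant form is removed. The weight $\nu=0$ gives the first two summands, by 2.1; if $\check H=\SO_2$, the second comes from $P_0$. The weights with $\Delta(\nu)=2$ give the third summand when $\bar\nu=2\epsilon_1$, and the fourth when $\bar\nu=\epsilon_1+\epsilon_2$. For $\dim W=4$ the latter weights are $(1,\pm1)$ in the split case and $(1;1)$ in the nonsplit case.

For the growth, note that the Cartan product with a highest vector embeds $U^\lambda$ in $U^{\lambda+\nu}$, and $U^\lambda(0)$ in $U^{\lambda+\nu}(\nu)$. The sum of $\dim U^\lambda\cdot\dim U^\lambda(0)$ over the weights of $\check G$ of size $\le D$ has order $D^{\dim\check G-\rk\check G}$. Indeed, it measures the growth of the functions on the quotient of $\check G^0$ by a maximal torus. The same holds for $\check H$.

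Now sum (\ref{eq_monopole}) over the weights $(\lambda+\bar\nu,\mu+\nu)$, with $\lambda,\mu,\nu$ of size $\le D$, and keep the part of $P_\nu$ of degree $\le D$. The choice of $\nu$ and the series $P_\nu$ each contribute a factor of order $D^{\rk\check H}$, and all degrees are $O(D)$. We obtain the exponent
$$
\dim\check G-\rk\check G+\dim\check H+\rk\check H .
$$
For $(\Sp_{2m},\SO_{2m})$, $(\Sp_{2m},\Or_{2m-1})$, $(\SO_{2m+2},\Sp_{2m})$, $(\Or_{2m+1},\Sp_{2m})$ it equals $2m\cdot2m$, $2m(2m-1)$, $2m(2m+2)$, $2m(2m+1)$ respectively. In each case this is $\dim M$.
\end{proof}

\pa{5.2} A dominant weight is called {\it deep} if it is sufficiently far from the walls.

\begin{Pp}\label{Pp_mult}
i) $\cB_\lambda$ is the IC-sheaf of a $K_H$-orbit $O_\lambda$ of dimension $d(\lambda)$. For $y\in O_\lambda$ the variety $\Phi_\lambda(y)$ is one point, with respect to which $y$ is in position exactly $\lambda$.\\
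ii) The map $\lambda\mapsto O_\lambda$ is a bijection onto the set of orbits, and $h=\lambda_1$ on $O_\lambda$.\\
iii) For deep $\lambda$ the stabilizers of the points of $O_\lambda$ are pro-unipotent.
\end{Pp}
\begin{proof} i) By the decomposition theorem, $\cB_\lambda$ is a self-dual sum of shifted irreducible perverse sheaves. By (\ref{eq_ext}) and Proposition~\ref{Pp_low}, $\dim\Hom(\cB_\lambda,\cB_\mu)=\delta_{\lambda\mu}$. So the $\cB_\lambda$ are irreducible, perverse and pairwise non-isomorphic. By Proposition~\ref{Pp_orbits}, $\cB_\lambda$ is the IC-sheaf of an orbit $O_\lambda$, with constant coefficients.

On the other hand, $\cB_\lambda$ is the direct image of the IC-sheaf of an irreducible variety of dimension $d(\lambda)$, under a proper map with fibres $\Phi_\lambda(y)$. So its stalk at $y$ in degree $-d(\lambda)$ contains $\on{H}^0(\Phi_\lambda(y))$. It follows that $O_\lambda$ is dense in the image and has dimension $d(\lambda)$. The fibres over $O_\lambda$ are then finite and connected. They miss the boundary of the Schubert cell for dimension reasons.

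\smallskip\noindent
ii) Let $x\in\bGr$. After translating $x$ by $H(F)$, we can find one Borel subgroup $B\in\Fl^0(F)$ that satisfies Proposition~\ref{Pp_orbits} iii) for both $x_0$ and $x$. Choose a maximal torus of $B$ whose apartment contains $x_0$. Label its coweights so that $t^{-\mu}ut^\mu\to1$ for unipotent $u\in B(F)$ as $\mu$ becomes deep. Write $x=ut^\nu x_0$ with such a $u$.

Let $\bGr^\mu(x)$ be the cell of type $\mu$ centred at $x$. There is a ${\bf K}_x$-equivariant surjection $\Fl(F)\to\bGr^\mu(x)$ sending $B$ to $ut^{\nu+\mu}x_0$. So the $H_x$-orbit of this point is dense in $\bGr^\mu(x)$. For $x=x_0$ this shows that $t^\mu x_0\in O_\mu$. For general $x$ and deep $\mu$ we have $ut^{\nu+\mu}x_0=t^{\nu+\mu}x_0$.

Let $\cG$ be the IC-sheaf of the orbit of $x$, and let $\mu$ be deep. As in i), the complex $U^\mu*\cG$ has support $\bar O_{\mu+\nu}$. Being semisimple and self-dual, it has a summand $\cB_{\mu+\nu}[i]$ with $i\ge0$. Hence
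$$
\Hom((U^\mu)^**\cB_{\mu+\nu},\cG[-i])\ne0 .
$$
The first argument is a direct sum of perverse sheaves $\cB_\kappa$. So $i=0$ and $\cG$ is one of the $\cB_\kappa$.

A lattice $L$ in position $\lambda$ with respect to $L_0$ lies in $t^{-\lambda_1}L_0$. It contains $t^{-\lambda_1}v$ for some primitive isotropic $v\in L_0$. For generic $L$ we may take $v$ generic, and then $(v,e^*)$ is a unit. So $h=\lambda_1$ on $O_\lambda$.

\smallskip\noindent
iii) Let $y=t^\lambda x_0$. Since $\Phi_\lambda(y)=\{x_0\}$, we have $H_y\subset{\bf K}_{x_0}\cap{\bf K}_y$. For deep $\lambda$ the latter group fixes $B$ modulo a high power of $t$. By Proposition~\ref{Pp_orbits} i), $H_y$ lies in a small congruence subgroup of $K_H$.
\end{proof}

In particular, the Hecke functors are exact on $\cD_0$.

\sect{6. Purity and generators}

\pa{6.1} Now let $r$ be arbitrary. For $\lambda=(a,\lambda')$ set $O_\lambda=N(F)\imath_a(O_{\lambda'})$.

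\begin{Cor}\label{Cor_orbits}
i) The $O_\lambda$ with $\lambda$ dominant are exactly the relevant orbits. Their stabilizers are connected, and are pro-unipotent for deep $\lambda$. If $O_\kappa$ lies in the boundary of $O_\lambda$, then $d(\kappa)<d(\lambda)$.\\
ii) The object $\cB_\lambda$ is supported on $\bar O_\lambda$, and all its $!$-fibres lie in degrees $\le d(\lambda)$. At a point of $O_\lambda$ the $!$-fibre is a line in degree $d(\lambda)$.\\
iii) Let $Z$ be a closed union of orbits. The objects of $\cD$ supported on $Z$ are generated by the $\cB_\kappa$ with $O_\kappa\subset Z$.
\end{Cor}
\begin{proof} i) The first two assertions follow from Lemma~\ref{Lm_strata} and Propositions~\ref{Pp_orbits} and \ref{Pp_mult}. For $y\in O_\lambda$, the closure $\bar O_\lambda$ is the union of the closures of the orbits $K_HN_jy$. For large $j$ these orbits have dimension $d(\lambda)+\dim N_j/N_0$. This gives the last assertion.

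ii) A generic point of $\bGr^\lambda(x_0)$ lies in $S_a$ and projects to a generic point of the cell of type $\lambda'$. So it lies in $O_\lambda$, which gives the support. The rest follows from (\ref{eq_fibre}), Lemma~\ref{Lm_top} and Proposition~\ref{Pp_mult} i).

iii) An object supported on $Z$ is a finite extension of shifts of the $*$-extensions of the rank one objects on the $O_\kappa\subset Z$. By ii), such an extension differs from $\cB_\kappa$ by an object supported on the boundary of $O_\kappa$. Conclude by induction on $d(\kappa)$.
\end{proof}

\pa{6.2} We use the following theorem of Braden (\cite{B}, Theorem~8). Let $\Gm$ act on a normal projective variety $Z$, with fixed locus $Z^0$ and attracting locus $Z^+$. Then $!$-restriction to $Z^+$ followed by $*$-restriction to $Z^0$ takes equivariant pure complexes to pure complexes of the same weight.

\begin{Pp}\label{Pp_pure} Each $A^i$ is pure of weight $i$, and $A$ is free over $\on{H}^\bullet(BK_H)$. The dg algebra $\bf A$ is formal.
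\end{Pp}
\begin{proof} It suffices to show that the $i$-th cohomology of $(U*\delta)^!_{x_0}$ is pure of weight $i$. Indeed, the spectral sequence computing the equivariant cohomology (\ref{eq_hom}) then degenerates, and Appendix~A.2 applies.

\Step1 Let $\cK_j$ be the intermediate extension of $\omega\otimes\psi^*\cL$ from the finite-dimensional orbit $N_jx_0$, where $\omega$ is the dualizing complex. It is pure of weight zero, and so is $U*\cK_j$.

Fix a bounded closed subset $Y\subset\Gr_V$. For large $j$ we have $Y\cap N_jx_0=Y\cap O_0$, and $N_j$ contains the stabilizers in $N(F)$ of all points of $Y$. The boundary of $N_jx_0$ lies in the boundary of $S_0$, where $\psi$ is nontrivial on these stabilizers. So $\cK_j$ and $\delta$ have the same $!$-restriction to $Y$.

Hence $(U*\delta)^!_{x_0}=(U*\cK_j)^!_{x_0}$ for large $j$. Also, $U*\cK_j$ is $\psi^*\cL$-equivariant under any given $N_i$ once $j$ is large.

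\Step2 Choose an orthogonal basis of $\cO e\oplus L_W$ containing $e$, with norms $1$ or $t$. Let $\Gm$ act on $V$ semilinearly, giving $t$ weight 2 and a basis vector of norm $t^i$ weight $i$. Then $e^*$ has a weight $w\in\{0,\pm1\}$. Give $v_{\pm i}$ the weight $\pm(2(r+1-i)+w)$.

Conjugation by $\Gm$ preserves $G(F)$, $H(F)$, $K_H$, the groups $N_j$, the character $\psi$ and the stabilizer of $x_0$. So $U*\cK_j$ is $\Gm$-equivariant.

Put $\Lambda=\imath_0(L_0)$. The tangent space to $\Gr_V$ at $x_0$ is $\wedge^2V/\wedge^2\Lambda$. The lattice $L_0$ has a basis of eigenvectors whose weights are zero, except for at most one weight $1$ and at most one weight $-1$. So a complement to $\on{Lie}N$ in $\wedge^2\Lambda$ has a basis of eigenvectors of weights $\le1$. Since $t^{-1}$ has weight $-2$, all tangent vectors of weight $\ge0$ come from $\on{Lie}N(F)$.

\Step3 Let $N^+\subset N(F)$ be the subgroup of weights $\ge0$. Let $Z$ be a large Schubert variety through $x_0$. By Step~2, the smooth orbit $N^+x_0$ is a neighbourhood of $x_0$ in $Z^+$. The $!$-restriction of $U*\cK_j$ to this orbit is
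$$
(U*\delta)^!_{x_0}\otimes\omega\otimes\psi^*\cL .
$$
By Braden's theorem its restriction to the fixed locus is pure of weight zero near $x_0$. That locus is smooth near $x_0$, and the complex is lisse on it. So it is pointwise pure.
\end{proof}

\pa{6.3} The next statement is the main step.

\begin{Pp}\label{Pp_gen} If $A^{<0}=0$ and $A^0=\Qlb$, then $A$ is generated by $A^1$.
\end{Pp}
\begin{proof} Suppose that $U^*$, with $U$ irreducible, occurs in $A^{>0}/(A^{>0})^2$ in a degree $i\ge2$. Restricting $U$ to the principal $\on{SL}_2$, we find a weight $\nu$ of $U$ with $d(\nu)\in\{0,1\}$. For deep $\mu$ we have $U^{\mu+\nu}\subset U^\mu\otimes U$. By (\ref{eq_ext}) there is then a morphism
$$
f:\cB_\mu\to\cB_{\mu+\nu}[i]
$$
that is not a sum of products of two morphisms of positive degree between objects $\cB_\kappa$.

Let $Z=\bar O_\mu-O_\mu$ and $y\in O_\mu$. The stabilizer of $y$ is connected and pro-unipotent. So, over the complement of $Z$, the morphisms $\cB_\mu\to\cB_{\mu+\nu}[i]$ form the space $\on{H}^{d(\mu)+i}((\cB_{\mu+\nu})^!_y)$. This space vanishes by Corollary~\ref{Cor_orbits} ii), since $d(\mu)+i>d(\mu+\nu)$.

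Hence $f$ factors through the $!$-restriction of $\cB_{\mu+\nu}$ to $Z$. By Corollary~\ref{Cor_orbits}, this restriction lies in the subcategory generated by the $\cB_\kappa$ with $d(\kappa)<d(\mu)$. By formality and Appendix~A.1, $f$ is a sum of compositions
$$
\cB_\mu\to\cB_\kappa[j]\to\cB_{\mu+\nu}[i]
$$
with such $\kappa$. As $\kappa\ne\mu,\mu+\nu$, both factors have positive degree. This is a contradiction.
\end{proof}

\sect{7. The algebra $A$}

\pa{7.1 {\scshape Commutativity}} Let $\Gamma'=\check G^0\times\check H$. This group differs from $\Gamma$ only if $V$ is nonsplit, and then $\Gamma=\Gamma'\times\{\pm(1,1)\}$. The element $-(1,1)$ acts trivially on $M$. It also acts trivially on $A$, because $H(F)\to G(F)$ preserves the parity of connected components. So nothing is lost by restricting $A$ and $M$ to $\Gamma'$.

For $r\ge1$ we will prove in 7.3 that, for all $i,s$ and $U\in\Rep(\check H)$,
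\begin{equation}\label{eq_count}
\dim(A^i\otimes\St_V^{\otimes s}\otimes U)^{\Gamma'}=\dim(\Sym^iM\otimes\St_V^{\otimes s}\otimes U)^{\Gamma'} .
\end{equation}
Every irreducible representation of $\Gamma'$ occurs in some $\St_V^{\otimes s}\otimes U$. So, given (\ref{eq_count}), an injective or surjective equivariant map $\Sym^iM\to A^i$ is bijective.

\begin{Lm}\label{Lm_comm} Assume that $A$ is generated by $A^1=M$ and that $A^2\iso\Sym^2M$ as a $\Gamma$-module. If $r\ge1$, assume also (\ref{eq_count}). Then $A$ is commutative.
\end{Lm}
\begin{proof} Write $M=E_1\otimes E_2$ as in 5.1. If $\dim E_2\ne2$, then $\Sym^2E_j$ and $\wedge^2E_j$ have no common constituent, for $j=1,2$. The same then holds for $\Sym^2M$ and $\wedge^2M$. So the product $\wedge^2M\to A^2$ is zero.

Let $\dim E_2=2$, so that $\check H=\Gm$. Choose a symplectic basis of $E_1$, with Gram matrix $\omega_{ij}$ and inverse matrix $\omega^{ij}$. It gives bases $x_i$ and $y_i$ of the parts of $A^1$ of weight $1$ and $-1$. The parts of $A^2$ of weight $\pm2$ are isomorphic to $\Sym^2E_1$. So the $x_i$ commute with each other, and so do the $y_i$.

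The weight zero part of $A^2$ is the multiplicity free module $E_1\otimes E_1$. Consider the element of $G(F)$ that acts by $-1$ on $W^\perp$ and interchanges the two vectors of a hyperbolic basis of $L_W$. It fixes $x_0$ and $\psi$, and it inverts $H$. So it induces a $\check G$-equivariant automorphism of $A$ that interchanges the span of the $x_iy_j$ with that of the $y_ix_j$.

These two spans together generate the weight zero part, so each is the whole of it. Thus
$$
y_ix_j=\alpha\,x_jy_i+\beta\,x_iy_j+\gamma\,\omega_{ij}\eta,\qquad\eta=\textstyle\sum\omega^{ij}x_iy_j\ne0,
$$
for some constants $\alpha,\beta,\gamma$. The invariant $\eta$ spans $\on{H}^2(BK_H)$. It is central because $H$ is commutative, and it is not a zero divisor by Proposition~\ref{Pp_pure}.

If $r=0$, then $\dim E_1=2$ and we may take $\beta=0$. If $r\ge1$, the multiplication $\Qlb[x]\otimes\Qlb[y]\to A$ is onto, hence bijective by (\ref{eq_count}). Take $i\ne j$ with $\omega_{ij}=0$. The identity $y_ix_ix_j=y_ix_jx_i$ gives $\beta^2(x_i^2y_j-x_ix_jy_i)=0$, so again $\beta=0$.

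For $\omega_{ij}=1$ the same identity gives $\gamma(\alpha-1)=0$. The equality $\eta x_i=x_i\eta$ gives $\alpha+\gamma=1$. Hence $\gamma=0$ and $\alpha=1$.
\end{proof}

\pa{7.2 {\scshape Corank one}} Let $r=0$. By Propositions~\ref{Pp_low} and \ref{Pp_gen} and Lemma~\ref{Lm_comm}, $A$ is a graded quotient of $\Sym M$. A proper quotient would satisfy $\dim A^{\le D}=O(D^{\dim M-1})$, contrary to Proposition~\ref{Pp_low}. So $A=\Sym M$.

\pa{7.3 {\scshape Bernstein--Szeg\H{o} polynomials}}

\begin{Pp}\label{Pp_count} Equality (\ref{eq_count}) holds for $r\ge1$.
\end{Pp}
\begin{proof} Let $n$ and $n_0=n-r$ be the ranks of $\check G_V$ and $\check G_{V_0}$, and let $m=[\dim W/2]$. Representations of these two groups are restricted to the neutral components. Let $\cR$ be the ring of Laurent series in $q$ over the rational representation ring of $\check H$. Put
$$
\phi(z)=\textstyle\sum_i(-qz)^i[\wedge^i\St_W],\qquad\deg\phi\le2m .
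$$

\Step1 Define $\kappa$, a sign $\pm$, and $j_0=\kappa+n_0$ by the table
$$
\begin{array}{c|ccc}
\check G^0&\Sp_{2n}&\SO_{2n}&\SO_{2n+1}\\ \hline
\kappa&1&0&1/2\\
\pm&-&+&-\\
j_0&m+1&m+1&m+1/2
\end{array}
$$
Let $\cE$ be the $\cR$-span of the $\xi_j=z^j\pm z^{-j}$, $j\in\kappa+\ZZ_{\ge0}$, filtered by $j$. Equip it with the form
$$
(f,g)=\pm\tfrac12\;\mbox{constant term of }\frac{f(z)g(z)}{\phi(z)\phi(z^{-1})} .
$$

Divide by the Weyl denominator $\xi_{\kappa+n-1}\wedge\dots\wedge\xi_\kappa$. This identifies $\wedge^n\cE$ with the representation ring of $\check G^0$ over $\cR$; for $\SO_{2n}$ we get its $\Or_{2n}$-invariant part. Multiplication by $\St_V$ becomes $\sum_i(z_i+z_i^{-1})$, plus 1 for $\SO_{2n+1}$. By Weyl's integration formula, the induced form on $\wedge^n\cE$ is
\begin{equation}\label{eq_form}
(f,g)\mapsto\textstyle\sum_iq^i\,[(f\otimes g\otimes\Sym^iM)^{\check G^0}],
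\end{equation}
up to an invertible factor independent of $n$. The same holds for $V_0$ and $\wedge^{n_0}\cE$. There the condition $\lambda_1\le b$ defines the submodule $\wedge^{n_0}\cE_{<j_0+b}$.

Set $p_j=z^j\phi(z^{-1})\pm z^{-j}\phi(z)$, so that $(z+z^{-1})p_j=p_{j+1}+p_{j-1}$. Let $j\ge j_0$. Since $\deg\phi<2j$ and $1/\phi(z)\in1+z\cR[[z]]$, we have
\begin{equation}\label{eq_BS}
p_j\in\xi_j+\cE_{<j},\qquad(p_j,\cE_{<j})=0,\qquad(p_j,p_j)=1 .
\end{equation}
Moreover, $p_{j_0-1}\in\cE_{<j_0}$ in the first two columns of the table. In the third,
\begin{equation}\label{eq_edge}
p_{j_0-1}\in-q^{2m}p_{j_0}+\cE_{<j_0}.
\end{equation}

\Step2 For a mixed object $\cG$ of $\cD_0$ put
$$
[\cG]=\textstyle\sum_{i,w}(-1)^i(-q)^w[\gr_w{}^p\!\on{H}^i\cG],
$$
where a constituent $\cB_\lambda$ is counted as $U^\lambda$. This class is additive and commutes with Hecke functors, and $[\cG\langle-1\rangle]=q[\cG]$. Let $\Gamma_0$ and $M_0$ refer to the pair $(V_0,W)$. By 7.2 and purity,
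\begin{equation}\label{eq_Euler}
\sum_{i,w}(-1)^i(-q)^w\dim\gr_w\Ext^i(\cB_\lambda,\cG)=\sum_iq^i\dim\Hom_{\Gamma_0}(U^\lambda,[\cG]\otimes\Sym^iM_0).
\end{equation}
By Proposition~\ref{Pp_mult} ii), $\tau_b\cG$ is built from the $\cB_\lambda$ with $\lambda_1\le b$, and the cone of $\tau_b\cG\to\cG$ is right orthogonal to them. So $[\tau_b\cG]$ is the orthogonal projection of $[\cG]$ to the span of these $U^\lambda$. The projection is unique, because modulo $q$ the form (\ref{eq_form}) is the standard one.

\Step3 Let $\cF=(\St_V^{\otimes s}\otimes U)*\delta$. By Lemma~\ref{Lm_Pieri} and induction on $s$, the classes $[\cF_a]$ are $\Or_{2n_0}$-invariant in the second column. So in all cases $[\cF_a]\in\wedge^{n_0}\cE_{<j_0+a_r}$. Put
$$
j_i=j_0+a_i+r-i,\qquad p_a=p_{j_1}\wedge\dots\wedge p_{j_r},\qquad\on{ch}\cF=\sum_ap_a\wedge[\cF_a]\in\wedge^n\cE,
$$
the sum being over $a_1\ge\dots\ge a_r\ge0$. We claim that $\on{ch}(\St_V*\cF)=\St_V\cdot\on{ch}\cF$.

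By (\ref{eq_BS}), an element of $\wedge^{n_0}\cE_{\le j_r}$ differs from its projection to $\wedge^{n_0}\cE_{<j_r}$ by a multiple of $p_{j_r}$. So the functors $\tau_{a_r}$ in Lemma~\ref{Lm_Pieri} may be dropped after multiplying by $p_a$. On the other hand,
$$
\St_V\cdot(p_a\wedge[\cF_a])=\sum_{i,\pm}p_{a\pm\epsilon_i}\wedge[\cF_a]+p_a\wedge\St_{V_0}[\cF_a].
$$
If $a\pm\epsilon_i$ is not decreasing, then $p_{a\pm\epsilon_i}$ has two equal factors and vanishes.

The only remaining terms to compare are $p_{a-\epsilon_r}\wedge[\cF_a]$ with $a_r=0$. Here $[\cF_a]$ lies in the top exterior power of $\cE_{<j_0}$. So the term vanishes in the first two columns. In the third it equals $-q^{2m}p_a\wedge[\cF_a]$, by (\ref{eq_edge}). This accounts exactly for the summand omitted in Lemma~\ref{Lm_Pieri}, since $\dim V_0-2=2m$. The claim follows.

\Step4 By (\ref{eq_BS}) we have $\on{ch}\delta=1$, so $\on{ch}\cF=\St_V^{\otimes s}\otimes U$. Again by (\ref{eq_BS}), $(1,\on{ch}\cF)=(1,[\cF_0])$. Take $\check H$-invariants in this equality, and use (\ref{eq_form}) on both sides.

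The left side becomes the generating series of the right side of (\ref{eq_count}). By (\ref{eq_hom}) and (\ref{eq_Euler}), the right side becomes
$$
\textstyle\sum_{i,w}(-1)^i(-q)^w\dim\gr_w(A^i\otimes\St_V^{\otimes s}\otimes U)^{\Gamma'} .
$$
By Proposition~\ref{Pp_pure}, only $w=i$ occurs.
\end{proof}

\pa{7.4 {\scshape Higher corank}} Let $r\ge1$. By (\ref{eq_count}), $A^{<0}=0$ and $A^0=\Qlb$. The case $i=s=1$ shows that $A^1$ contains $M$, so $A^1=M$. By Proposition~\ref{Pp_gen}, $A$ is generated by $M$.

Write $\St_V^{\otimes2}=\Qlb\oplus U_1\oplus U_2$. Since $\dim V\ge5$, the representations $U_1,U_2$ are irreducible, and their dimensions differ. Both $A^2$ and $\Sym^2M$ are quotients of $M^{\otimes2}$. So each has the form
$$
C_0\oplus(U_1\otimes C_1)\oplus(U_2\otimes C_2),\qquad C_j\in\Rep(\check H).
$$
Take $i=2$ in (\ref{eq_count}). The cases $s=0$ and $s=2$ determine $C_0$ and $C_1+C_2$.

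As $s\to\infty$ through even integers, $[\St_V^{\otimes s}:U_j]/[\St_V^{\otimes s}:\Qlb]$ tends to $\dim U_j$. Indeed, the $s$-th power of the character of $\St_V$ concentrates at the scalars $\pm1$ of a maximal compact subgroup. So (\ref{eq_count}) also determines $(\dim U_1)C_1+(\dim U_2)C_2$.

Hence $A^2\iso\Sym^2M$. By Lemma~\ref{Lm_comm}, $A$ is a quotient of $\Sym M$. By (\ref{eq_count}), $A=\Sym M$.

\pa{7.5 {\scshape End of the proof of Theorem~\ref{Th1}}} The $\cB_\lambda$ generate $\cD$ by Corollary~\ref{Cor_orbits}. The algebra $\bf A$ is formal by Proposition~\ref{Pp_pure}, and $A=\Sym M$. So 2) follows from Appendix~A.1.

By Appendix~A.3, $\cD$ is the bounded derived category of equivariant $\wedge M$-modules, and the irreducible modules correspond to the $\cB_\lambda$. Their supports are given by Corollary~\ref{Cor_orbits}. It remains to see that the resulting t-structure is the one defined by $\cD^{\ge0}$.

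The Hecke functors are exact on $\cD_0$, and $\tau_b$ is left exact. So, by Lemma~\ref{Lm_Pieri}, the Hecke functors preserve $\cD^{\ge0}$. In particular, $\cB_\lambda\in\cD^{\ge0}$. Conversely, let $\cF\in\cD^{\ge0}$ and $i>0$. Then (\ref{eq_hom}) gives
$$
\Hom(\cB_\lambda[i],\cF)=\Hom(\delta_0[i],((U^\lambda)^**\cF)_0)=0 .
$$
So the two t-structures agree. This proves 1) and 3). \qed

\sect{Appendix A. Perfect modules}

\medskip\noindent
We recall the standard homological facts used above.

\pa{A.1} Let $\Rep(\Gamma)$ act on an idempotent complete pretriangulated dg category $\cD$ generated by the objects $U*\delta$. Then $\cD\iso\Perf^\Gamma({\bf A})$, compatibly with the action, where $\bf A$ is defined as in 3.2.

Suppose that $\bf A$ is formal. Then $\cD$ is the category of perfect modules over the graded category $\cS$ whose objects are the $\cB_\lambda$ and whose morphisms are the Ext groups. Let $\Xi$ be a set of weights, and let $\cS'$ be the quotient of $\cS$ by the ideal generated by the identities of the $\cB_\kappa$, $\kappa\in\Xi$.

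Extension of scalars from $\cS$ to $\cS'$ kills the triangulated subcategory generated by these $\cB_\kappa$. So a morphism of $\cS$ that factors through this subcategory lies in the ideal.

\pa{A.2} Assume that the multiplicity spaces of each $A^i$ are finite-dimensional, and that Frobenius acts on $\bf A$ with $A^i$ pure of weight $i$. Then $\bf A$ is equivariantly formal (cf.\ \cite{BF}).

Indeed, take a minimal $A_\infty$-model in representations of $\Gamma$. Its first nonzero higher product $m_j$, $j\ge3$, defines a Frobenius invariant Hochschild class of internal degree $2-j$. The cochains of that degree have weight $2-j\ne0$, so the class vanishes. We can therefore remove $m_j$ by an $A_\infty$-isomorphism and continue. The process converges, since the arities of these corrections tend to infinity.

\pa{A.3} By Koszul duality, $\RHom_{\wedge M^*}(\Qlb,\cdot)$ identifies the bounded derived category of finite-dimensional $\Gamma$-equivariant $\wedge M^*$-modules with $\Perf^\Gamma(\Sym M)$. It sends $U$, with $M^*$ acting by zero, to $U\otimes\Sym M$ (cf.\ \cite{BFT}, Sect.~2.2). In our situation $M^*\iso M$.

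\end{document}
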